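\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}

\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\dic}{\vec\chi}
\newcommand{\acy}{\vec\alpha}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\KL}{KL}

\title{The logarithmic gain for acyclic sets and colourings\\ of oriented graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Erd\H{o}s and Neumann-Lara, and later McDiarmid and Mohar, conjectured that every
oriented graph of maximum degree $\Delta$ can be partitioned into $O(\Delta/\log\Delta)$
acyclic sets. The best general bounds have been linear in $\Delta$. We prove that every
oriented graph with $n$ vertices and average degree $d$ has an acyclic set of size
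$\Omega(n\log d/d)$, the order conjectured by Aharoni, Berger and Kfir. We prove the
fractional form of the colouring conjecture, and the conjecture itself when
$n\le\exp(\Delta^{1-\varepsilon})$. With no restriction on $n$ we prove the bound
$O(\Delta\log\log\Delta/\log\Delta)$. This last bound holds even if each vertex is only
assumed to have in-degree \emph{or} out-degree at most $\Delta$.
\end{abstract}

\section{Introduction}

An \emph{oriented graph} is a finite digraph with no loops, parallel arcs or digons.
Degrees, neighbourhoods and distances refer to the underlying graph unless we say
otherwise. A vertex set is \emph{acyclic} if it induces no directed cycle. We write
$\acy(D)$ for the largest size of an acyclic set of $D$. The \emph{dichromatic number}
$\dic(D)$ is the least number of acyclic sets that cover $V(D)$. Its fractional version
$\dic_f(D)$ is the least $q$ for which some random acyclic set contains every vertex with
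probability at least $1/q$. Logarithms are natural unless a base is shown.

Harutyunyan and Mohar \cite{HM12} constructed oriented graphs with maximum degree at most
$\Delta$, arbitrarily large girth and $\acy=O(n\log\Delta/\Delta)$. Their examples show that
the following conjecture would be best possible. It goes back to Erd\H{o}s and Neumann-Lara
\cite{Erd79}, and is stated in \cite{HM12} as a conjecture of McDiarmid and Mohar.

\begin{conjecture}\label{conj}
Every oriented graph $D$ of maximum degree $\Delta$ has $\dic(D)=O(\Delta/\log\Delta)$.
\end{conjecture}

Aharoni, Berger and Kfir \cite{ABK} made the corresponding conjecture for a single acyclic
set: average degree $d$ should force an acyclic set of order $n\log d/d$. They also proposed
a leading constant.

\paragraph{Previous results.}
To our knowledge, all general bounds for these problems have been within a constant factor
of the greedy bounds. After work of Harutyunyan and Mohar \cite{HM11} and Golowich
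\cite{Gol}, the best colouring bound is $\dic(D)\le\Delta/3+2$, due to Kawarabayashi and
Picasarri-Arrieta \cite{KP}. If one assumes only that every vertex has in-degree or
out-degree at most $k$, the best bound is $\dic(D)\le k-1$ for large $k$, due to Harutyunyan,
Kawarabayashi, Picasarri-Arrieta and Puig i Surroca \cite{HKPP}.

The order $n\log d/d$ is known for random oriented graphs \cite{SS} and random regular
oriented graphs \cite{HMP}. The logarithmic gain is also known when the underlying graph is
$K_r$-free for a fixed $r$, since it then holds for independent sets and proper colourings.
For $r=3$ this is due to Ajtai, Koml\'os and Szemer\'edi and to Johansson (see \cite{AS,MR}).
For $r\ge4$ it was proved recently by OpenAI \cite{OAI1,OAI2}; see also \cite{DDMNS}. Those
results do not cover general oriented graphs, whose underlying graphs may contain
$K_{\Delta+1}$.

\paragraph{New results.}

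\begin{theorem}\label{thm:alpha}
Every oriented graph $D$ with $n$ vertices and average degree at most $d$ satisfies
\[
 \acy(D)\ge\Big(\frac16-o(1)\Big)\frac{n\log_2 d}{d},
\]
where $o(1)\to0$ as $d\to\infty$, uniformly in $D$.
\end{theorem}

\begin{theorem}\label{thm:frac}
Let $D$ be an oriented graph with $n$ vertices and maximum degree at most $\Delta$, where
$\Delta\ge2$.
\begin{enumerate}
\item[(a)] $\dic_f(D)\le C\Delta/\log\Delta$ for an absolute constant $C$.
\item[(b)] If $0<\varepsilon<1$ and $n\le\exp(\Delta^{1-\varepsilon})$, then
$\dic(D)\le C_\varepsilon\Delta/\log\Delta$.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{thm:col}
There is an absolute constant $C$ with the following property. If $k\ge3$ and every vertex
of an oriented graph $D$ has in-degree at most $k$ or out-degree at most $k$, then
\[
 \dic(D)\le C\,\frac{k\log\log k}{\log k}.
\]
In particular $\dic(D)=O(\Delta\log\log\Delta/\log\Delta)$ for all oriented graphs of maximum
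degree $\Delta$.
\end{theorem}

By the examples of \cite{HM12}, Theorems \ref{thm:alpha} and \ref{thm:frac}(a) are optimal up
to the constant. Theorem \ref{thm:frac}(b) is optimal up to the constant already for random
tournaments. Theorem \ref{thm:col} also proves, for all large $\tilde\Delta$, the conjecture
of Harutyunyan and Mohar \cite[Conjecture 1.5]{HM11} that oriented graphs satisfy
$\dic\le\lceil\tilde\Delta/2\rceil+1$, where $\tilde\Delta=\max_v\sqrt{d^+(v)d^-(v)}$.

We do not prove Conjecture \ref{conj} in full. When $n$ is unrestricted, a factor
$\log\log\Delta$ remains.

\paragraph{Method.}
We construct an acyclic set together with a topological order, one binary digit at a time.
Start with a model in which every arc inside the chosen set is penalised. Split the chosen
vertices at random into an early class and a late class. A quarter of the arcs now point
forward and need no penalty, so we can afford a larger penalty on the others. The main step,
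Lemma \ref{lem:harden}, shows that the backward arcs can then be forbidden altogether, at the
price of slightly relaxing the penalty inside the classes. Repeating this proves Theorem
\ref{thm:alpha} (Section \ref{sec:count}). Replicating vertices then gives the fractional
bound (Section \ref{sec:frac}).

To colour arbitrarily large graphs we need random acyclic sets with a bounded range of
dependence. Section \ref{sec:local} gives a local version of the construction, and this is
where the factor $\log\log\Delta$ is lost. Section \ref{sec:fair} turns its guarantee on the
expected size into a guarantee for every vertex. Section \ref{sec:col} finishes the proofs.

Several ingredients have precedents. The identity \eqref{eq:var} is a discrete case of the
variance formula for innovations of Gibbs point processes \cite{BMP}. Potentials of the form
``entropy minus edge weight'' are used for independent sets in \cite{OAI1}, following
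\cite{Dav}. Resampling a neighbourhood, and passing from the number of sets to their size,
are familiar from Shearer's work \cite{She}. Section \ref{sec:fair} uses the standard
fixed-point argument for equilibrium prices. Fan, Lu and Chen \cite{FLC} use a Neumann
series to split a digraph of bounded out-degree into layers, as we do in Section
\ref{sec:col}.

We use the inequalities of Chernoff, Hoeffding, Harris and Pinsker, and the symmetric local
lemma, in their standard forms. We write $\Ent$ for Shannon entropy and $\KL$ for relative
entropy. For a positive function $W$ and a distribution $\mu$ on a finite set, Jensen's
inequality gives
\begin{equation}\label{eq:gibbs}
 \Ent(\mu)+\E_\mu\log W\le\log\sum_xW(x).
\end{equation}

\section{Counting acyclic sets}\label{sec:count}

Let $a(D)$ be the number of acyclic sets of $D$, and let $e(S)$ be the number of arcs inside
$S$. Theorem \ref{thm:alpha} will follow from this comparison.

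\begin{theorem}\label{thm:count}
For every $0<\tau<1/8$ there is $\lambda>0$ such that every oriented graph $D$ satisfies
\[
 a(D)\ge\sum_{S\subseteq V(D)}\lambda^{|S|}\tau^{e(S)}.
\]
\end{theorem}

\subsection{The model}

A \emph{configuration of depth $j$} assigns a word $x_v\in\{0,1\}^j$ to each vertex $v$ of
some subset of $V(D)$. These vertices are \emph{occupied}. A \emph{site} is a pair $(v,w)$
with $v\in V(D)$ and $w\in\{0,1\}^j$. We identify a configuration $x$ with the set of sites
$(v,x_v)$.

Order words lexicographically. An arc $u\to v$ with both ends occupied is
\[
 \emph{forward}\text{ if }x_u<x_v,\qquad
 \emph{tied}\text{ if }x_u=x_v,\qquad
 \emph{bad}\text{ if }x_u>x_v.
\]
A bad arc is \emph{new} if $x_u$ and $x_v$ differ only in the last letter, and \emph{old}
otherwise. We use the same terms for a pair of sites at the two ends of an arc. Let $N$, $T$,
$B$ and $B_0$ count the occupied vertices, tied arcs, new bad arcs and old bad arcs of $x$.
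Give $x$ the weight
\begin{equation}\label{eq:W}
 W(x)=(\lambda2^{-j})^{N}\,t^{T}s^{B}\theta^{B_0},
\end{equation}
where $\lambda,t,s,\theta\in[0,1]$ and $0^0=1$.

Suppose that $\lambda,t,s>0$. For a configuration $x$ with $W(x)>0$ and a site $p$, put
\[
 \rho_p(x)=W(x+p)/W(x)
\]
if the vertex of $p$ is unoccupied, and $\rho_p(x)=0$ otherwise. Thus $0\le\rho_p\le2^{-j}$.

Define $\kappa_{pq}=0$ if the sites $p,q$ have the same vertex, including when $p=q$. Define
$\kappa_{pq}$ to be $t$, $s$ or $\theta$ if the pair is tied, new or old, respectively, and
$\kappa_{pq}=1$ in all other cases. Since two vertices are joined by at most one arc,
\begin{equation}\label{eq:kappa}
 \rho_q(x+p)=\kappa_{pq}\,\rho_q(x)\qquad\text{whenever }\rho_p(x)>0.
\end{equation}
This is where we use the absence of digons.

Let $x$ be random with law proportional to $W$. Reindexing the sum shows that, for any
function $f$,
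\begin{equation}\label{eq:insert}
 \E\sum_{p\in x}f(p,x-p)=\E\sum_p\rho_p(x)f(p,x).
\end{equation}
In particular, for $p\ne q$,
\begin{equation}\label{eq:onetwo}
 \PP(p\in x)=\E\rho_p,\qquad \PP(p,q\in x)=\kappa_{pq}\,\E\rho_p\rho_q .
\end{equation}
Set
\[
 \widetilde N=\sum_p\rho_p,\qquad
 \widetilde T=\sum_{\{p,q\}\text{ tied}}\rho_p\rho_q,\qquad
 \widetilde B=\sum_{\{p,q\}\text{ new}}\rho_p\rho_q .
\]
Then \eqref{eq:onetwo} gives
\begin{equation}\label{eq:tilde}
 \E N=\E\widetilde N,\qquad \E T=t\,\E\widetilde T,\qquad \E B=s\,\E\widetilde B .
\end{equation}

\subsection{Two inequalities}

For the rest of this section $\theta=0$, so old bad arcs are forbidden. Write
$Z_j(\lambda,t,s)=\sum_xW(x)$. This is a polynomial with nonnegative coefficients.

\begin{lemma}\label{lem:split}
For $j\ge0$ and $0<t\le1$, we have $Z_j(\lambda,t^{3/4},0)\le Z_{j+1}(\lambda,t,t)$.
\end{lemma}

\begin{proof}
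Take a configuration of depth $j$ with $N$ occupied vertices, $T$ tied arcs and no bad arcs.
Append an independent uniform bit to each word. Forward arcs stay forward. A tied arc stays
tied with probability $1/2$, becomes a new bad arc with probability $1/4$, and otherwise
becomes forward. By Jensen's inequality, the $2^N$ extensions have total weight at least
$(\lambda2^{-j})^Nt^{3T/4}$. Sum over the configurations of depth $j$.
\end{proof}

\begin{lemma}\label{lem:harden}
Let $j\ge1$, let $s,t>0$ with $s+t\le1$, and let $0<\lambda\le1-s$. Then
\[
 Z_j(\lambda,t,s)\le Z_j\Big(\frac{\lambda}{1-s},\,t+s,\,0\Big).
\]
\end{lemma}

\begin{proof}
We first show that, for all $0<\lambda\le1$ and $0<s,t<1$,
\begin{equation}\label{eq:pde}
 (1-s)\,\partial_sZ_j\le(1-t)\,\partial_tZ_j+\lambda\,\partial_\lambda Z_j .
\end{equation}
Let $x$ have law $W/Z_j$. Given real numbers $\xi_p$, put
\[
 X=\sum_{p\in x}\xi_p,\qquad Y=\sum_p\xi_p\rho_p,\qquad
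 K=\E\sum_{p,q}\xi_p\xi_q\kappa_{pq}\rho_p\rho_q,
\]
where the last sum is over ordered pairs. By \eqref{eq:onetwo},
$\E X^2=\E\sum_{p\in x}\xi_p^2+K$. By \eqref{eq:insert} and \eqref{eq:kappa},
\[
 \E XY=\E\sum_p\xi_p\rho_p(x)Y(x+p)=K.
\]
Therefore
\begin{equation}\label{eq:var}
 0\le\E(X-Y)^2=\E\sum_{p\in x}\xi_p^2+\E\sum_{p,q}\xi_p\xi_q(1-\kappa_{pq})\rho_p\rho_q .
\end{equation}

For a word $w\in\{0,1\}^{j-1}$, take $\xi_{(v,w0)}=1$ and $\xi_{(v,w1)}=-1$ for every $v$, and
$\xi_p=0$ at all other sites. Sum \eqref{eq:var} over $w$. The first term contributes $\E N$.
In the second term, only three kinds of pair contribute.
\begin{itemize}
\item Pairs of sites at the same vertex contribute
$\E\sum_{v,w}(\rho_{(v,w0)}-\rho_{(v,w1)})^2\le\E\sum_p\rho_p^2\le\E\widetilde N$.
\item Tied pairs contribute $2(1-t)\,\E\widetilde T$.
\item New bad pairs contribute $-2(1-s)\,\E\widetilde B$.
\end{itemize}
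Old bad pairs do not occur, because their words have different prefixes of length $j-1$.
Using \eqref{eq:tilde}, we obtain
\begin{equation}\label{eq:global}
 \frac{1-s}{s}\,\E B\le\frac{1-t}{t}\,\E T+\E N .
\end{equation}
Multiplying by $Z_j$ gives \eqref{eq:pde}.

Now take $\lambda,t,s$ as in the lemma. For $1\le r\le1/(1-s)$ set
\[
 \lambda(r)=\lambda r,\qquad t(r)=1-\frac{1-t}{r},\qquad s(r)=1-(1-s)r .
\]
Then $r\lambda'(r)=\lambda(r)$, $rt'(r)=1-t(r)$ and $rs'(r)=-(1-s(r))$. By \eqref{eq:pde} and
continuity, $Z_j(\lambda(r),t(r),s(r))$ is nondecreasing in $r$. At $r=1/(1-s)$ we have
$s(r)=0$ and $t(r)=t+s-ts\le t+s$, which proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:count}]
Put $\tau_0=\tau$, $t_j=\tau_j^{4/3}$ and $\tau_{j+1}=2t_j$. Then
$8\tau_{j+1}=(8\tau_j)^{4/3}$, so $\tau_j\to0$ and $\sum_jt_j<\infty$. Let
$\lambda_j=\prod_{i\ge j}(1-t_i)\in(0,1)$. The two lemmas give
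\[
 Z_j(\lambda_j,\tau_j,0)\le Z_{j+1}(\lambda_j,t_j,t_j)\le Z_{j+1}(\lambda_{j+1},\tau_{j+1},0).
\]
Hence, for every $j$,
\[
 \sum_S\lambda_0^{|S|}\tau^{e(S)}=Z_0(\lambda_0,\tau_0,0)\le Z_j(1,\tau_j,0).
\]
In the last expression, the configurations with a given occupied set $S$ have total weight at
most $1$. If $S$ is not acyclic, each of them has a tied or bad arc, so their total weight is
at most $\tau_j$. Thus $Z_j(1,\tau_j,0)\le a(D)+2^{|V(D)|}\tau_j$. Let $j\to\infty$ and take
$\lambda=\lambda_0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:alpha}]
Fix $\tau<1/8$, take $\lambda$ from Theorem \ref{thm:count}, and put $\beta=\log(1/\tau)$. Apply
\eqref{eq:gibbs} to the random set that contains each vertex independently with probability
$z=\log d/(\beta d)$. As $D$ has at most $nd/2$ arcs,
\[
 \log a(D)\ge nz\log\frac{\lambda}{z}-\frac{\beta ndz^2}{2}
 =\Big(\frac1{2\beta}-o(1)\Big)\frac{n\log^2d}{d}.
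\]
With $y=\acy(D)/n$ we also have $a(D)\le\sum_{i\le yn}\binom ni\le\exp(ny\log(e/y))$. The
function $y\log(e/y)$ increases on $(0,1]$. For fixed $\gamma>0$, its value at
$y=\gamma\log d/d$ is $(\gamma+o(1))\log^2d/d$. So $y\ge(1/(2\beta)-o(1))\log d/d$. Finally,
$2\beta\to6\log2$ as $\tau\to1/8$.
\end{proof}

\section{Fractional colouring}\label{sec:frac}

Let $D$ have maximum degree at most $\Delta$, and let $h:V(D)\to\mathbb Z_{\ge0}$. Define an
oriented graph $D_h$ as follows. Its vertices are the pairs $(v,\sigma)$ with
$\sigma\in\{0,1\}^{h(v)}$; we call these the \emph{copies} of $v$. There is an arc
$(u,\sigma)\to(v,\sigma')$ when $u\to v$ in $D$ and one of $\sigma,\sigma'$ is a prefix of the
other. We need three properties.
\begin{enumerate}
\item[(R1)] $D_h$ has $\sum_v2^{h(v)}$ vertices and average degree at most $2\Delta$. Indeed, an
arc $u\to v$ gives $\max(2^{h(u)},2^{h(v)})\le2^{h(u)}+2^{h(v)}$ arcs of $D_h$.
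\item[(R2)] For each infinite binary sequence $\omega$, the vertices $(v,\sigma)$ for which
$\sigma$ is a prefix of $\omega$ induce a copy of $D$.
\item[(R3)] Adding a fixed binary sequence to all the words $\sigma$, coordinatewise modulo $2$,
is an automorphism of $D_h$. These automorphisms act transitively on the copies of each vertex.
\end{enumerate}

\begin{proof}[Proof of Theorem \ref{thm:frac}(a)]
We may assume that $\Delta$ is large. By linear programming duality it suffices to find, for
all positive weights $(b_v)$, an acyclic set carrying an $\Omega(\log\Delta/\Delta)$ fraction of
the total weight. Scale so that all $b_v\ge1$, and put $h(v)=\lfloor\log_2b_v\rfloor$.

By (R1) and Theorem \ref{thm:alpha}, $D_h$ has an acyclic set $A$ with
$|A|=\Omega(\log\Delta/\Delta)\sum_vb_v$. Choose $\omega$ uniformly at random and restrict $A$
to the copy of $D$ in (R2). This gives an acyclic set $A_\omega$ of $D$, and
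\[
 \E\sum_{v\in A_\omega}b_v\ge\sum_v2^{h(v)}\,\PP(v\in A_\omega)=|A|. \qedhere
\]
\end{proof}

\section{A local procedure}\label{sec:local}

A \emph{typed} oriented graph is one in which each vertex has been assigned a type. A vertex
set is \emph{good} if it is acyclic and no arc inside it joins vertices of different types.
Subsets of good sets are good, and so are independent sets. Types are needed only to handle
the one-sided degree condition in Theorem \ref{thm:col}.

Throughout this section $d$ is a sufficiently large integer and $L=\log d$.

\begin{proposition}\label{prop:local}
There is a randomised procedure with the following properties. Its input is a typed oriented
graph with $n$ vertices, maximum degree at most $d$ and at most $L^2$ types. Its output is a
good set $I$, and:
\begin{enumerate}
\item[(i)] $\E|I|\ge nL/(200\,d\log L)$;
\item[(ii)] the law of $I$ is invariant under type-preserving automorphisms;
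\item[(iii)] the randomness consists of independent seeds, one for each vertex, and whether
$v\in I$ is determined by the vertices, arcs, types and seeds within distance $d^{15}$ of $v$.
\end{enumerate}
\end{proposition}

We use the model \eqref{eq:W} with one change. An arc between occupied vertices of different
types is always bad; it is new if $j=0$ and old if $j\ge1$. Arcs within a type are classified
as before. The parameters will always satisfy
\begin{equation}\label{eq:range}
 \theta=d^{-2},\qquad \tfrac12\le\lambda\le1,\qquad d^{-2}\le t\le1,\qquad d^{-2}\le s\le e^{-1}.
\end{equation}
In particular, every configuration has positive weight. The quantities $\rho_p$, $\kappa_{pq}$,
$\widetilde N$, $\widetilde T$ and $\widetilde B$ are defined as before.

For any distribution $\mu$ on configurations of depth $j$, put
\[
 F(\mu)=\Ent(\mu)+\E_\mu\log W .
\]
To \emph{resample at $v$} is to keep the configuration outside the closed neighbourhood of $v$
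and redraw it inside, with conditional probabilities proportional to $W$. Let $\mu^v$ be the
distribution obtained from $\mu$ by resampling at $v$. Let $U_v$ be the ball of radius $2$
about $v$, and define
\[
 \epsilon_v=\KL\big(\mu|_{U_v}\,\big\|\,\mu^v|_{U_v}\big).
\]
This depends only on $W$ and the marginal $\mu|_{U_v}$.

In a \emph{round}, every vertex draws an independent uniform priority in $[0,1]$. A vertex is a
\emph{centre} if it has the highest priority within distance $3$. We then resample at all the
centres.

\begin{lemma}\label{lem:round}
A round increases $F$ by at least $d^{-4}\sum_v\epsilon_v$.
\end{lemma}

\begin{proof}
Write $Z=\sum_xW(x)$, so that $F(\mu)=\log Z-\KL(\mu\,\|\,W/Z)$. By the chain rule and the
monotonicity of relative entropy under taking marginals,
\[
 F(\mu^v)-F(\mu)=\KL(\mu\,\|\,\mu^v)\ge\epsilon_v .
\]
Centres are at pairwise distance at least $4$, so resampling at another centre does not change
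the configuration on $U_v$. Thus, for a fixed set of centres, $F$ increases by at least the sum
of their $\epsilon_v$. Each vertex is a centre with probability at least $d^{-4}$. The centres
are independent of the configuration and $F$ is concave, so the lemma follows.
\end{proof}

The next lemma replaces \eqref{eq:global}. It loses a factor $\Lambda$, but it applies to every
distribution, with an error that Lemma \ref{lem:round} can pay for.

\begin{lemma}\label{lem:local}
Let $\Lambda=80L^4$. Under \eqref{eq:range}, every distribution $\mu$ satisfies
\[
 \frac{\E_\mu B}{s}\le\Lambda\Big(\frac{\E_\mu T}{t}+\E_\mu N\Big)+\frac nd+d^{10}\sum_v\epsilon_v .
\]
\end{lemma}

\begin{proof}
Let $\delta_v$ be the total variation distance between $\mu|_{U_v}$ and $\mu^v|_{U_v}$, and let
$\delta=\sum_v\delta_v$. By Pinsker's inequality, $\delta_v^2\le\epsilon_v$.

\medskip\noindent\emph{Step 1: approximate insertion identities.}
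Under $\mu^v$, the identities \eqref{eq:onetwo} hold for sites in the closed neighbourhood of
$v$. For these sites, $\rho_p$ depends only on the configuration on $U_v$. Also, the values
$\rho_p$ at any one vertex sum to at most $1$. Apply \eqref{eq:onetwo} under $\mu^v$ to the
vertex $v$ and to each arc leaving $v$. Then pass from $\mu^v$ to $\mu$ and sum over $v$. Since
$s,t\ge d^{-2}$, this gives
\begin{equation}\label{eq:approx}
 |\E_\mu(N-\widetilde N)|\le2\delta,\qquad
 |\E_\mu(T/t-\widetilde T)|\le2d^3\delta,\qquad
 |\E_\mu(B/s-\widetilde B)|\le2d^3\delta .
\end{equation}

\medskip\noindent\emph{Step 2: charging the new bad pairs.}
Fix a configuration. For a site $p$, let $\Gamma(p)$ be the set of sites that form a new bad
pair with $p$, and put
\[
 c_p=\sum_{q:\ \{p,q\}\text{ tied}}\rho_q,\qquad
 \pi_p=\frac{\rho_p}{1+c_p},\qquad
 G_p=\sum_{q\in\Gamma(p)}\pi_q .
\]
Both $c_p$ and $G_p$ are at most $d$. If $c_q\le c_p$, then
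$\rho_p\rho_q\le\rho_p(1+c_p)\pi_q$. Charge each new bad pair to a member with the larger value
of $c$. This proves the inequality in
\begin{equation}\label{eq:charge}
 \widetilde B\le\sum_p\rho_p(1+c_p)G_p,\qquad\qquad
 \sum_p\rho_p(1+c_p)=\widetilde N+2\widetilde T,
\end{equation}
and the equality holds by definition.

\medskip\noindent\emph{Step 3: $G_p$ is rarely large.}
Fix a site $p$ at a vertex $v$, and split $\Gamma(p)$ into at most $L^2$ \emph{groups} according
to type. All sites of $\Gamma(p)$ have the same word: the empty word if $j=0$, and otherwise the
word of $p$ with its last letter changed. So a group $\Gamma$ consists of at most $d$ sites at
distinct neighbours of $v$, and two sites of $\Gamma$ at adjacent vertices are tied. Call
$S\subseteq\Gamma$ \emph{independent} if it contains no tied pair, and put
\[
 Q_\Gamma=\sum_{S\subseteq\Gamma\text{ independent}}\ \prod_{q\in S}\rho_q,\qquad
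 \Pi_\Gamma=\sum_{q\in\Gamma}\pi_q .
\]
Note that $Q_\Gamma$ depends only on the configuration on $U_v$. We claim that
\begin{equation}\label{eq:Q}
 \log Q_\Gamma\ge\Pi_\Gamma/8 .
\end{equation}
If $c_q\le c_{q'}$, then $\pi_{q'}\le\rho_{q'}/(1+c_q)$. Charging each tied pair to a member with
the smaller value of $c$ therefore gives $\sum\pi_q\pi_{q'}\le\Pi_\Gamma$, where the sum is over
the tied pairs in $\Gamma$.

Choose $S\subseteq\Gamma$ by including each $q$ independently with probability
$z_q=\pi_q/4\le1/4$. By Harris's inequality,
\[
 \PP(S\text{ is independent})\ge\prod_{\{q,q'\}\subseteq\Gamma\text{ tied}}(1-z_qz_{q'})
 \ge e^{-\Pi_\Gamma/8}.
\]
Since $z_q/(1-z_q)\le\rho_q$, the same probability is at most
$Q_\Gamma\prod_q(1-z_q)\le Q_\Gamma e^{-\Pi_\Gamma/4}$. This proves \eqref{eq:Q}.

Next, $W(x)Q_\Gamma(x)$ is the sum of $W(x\cup S)$ over the independent sets $S\subseteq\Gamma$
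whose vertices are unoccupied in $x$. The pair $(x,S)$ is determined by $x\cup S$ and
$x\cap\Gamma$. Moreover, $\Gamma$ has at most $(d+1)^{4L}$ subsets of size at most $4L$.
Conditioning on the configuration outside the closed neighbourhood of $v$, we get
\[
 \E_{\mu^v}\big[Q_\Gamma\,\mathbf 1_{\{|x\cap\Gamma|\le4L\}}\big]\le(d+1)^{4L}.
\]
Let $\mathcal E_p$ be the event that some group $\Gamma$ has $|x\cap\Gamma|\le4L$ and
$Q_\Gamma>e^{5L^2}$. By Markov's inequality,
$\mu^v(\mathcal E_p)\le L^2(d+1)^{4L}e^{-5L^2}\le d^{-4}$. The event depends only on the
configuration on $U_v$, so
\begin{equation}\label{eq:Ep}
 \mu(\mathcal E_p)\le d^{-4}+\delta_v .
\end{equation}

\medskip\noindent\emph{Step 4: summing.}
If some group has $|x\cap\Gamma|>4L$, then $\rho_p\le2^{-j}s^{4L}\le2^{-j}d^{-4}$. If there is no
such group and $\mathcal E_p$ fails, then \eqref{eq:Q} gives $G_p\le40L^4$. So in all cases
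\[
 \rho_p(1+c_p)G_p\le40L^4\rho_p(1+c_p)+2d^2\,2^{-j}\big(d^{-4}+\mathbf 1_{\mathcal E_p}\big).
\]
There are $2^j$ sites at each vertex. By \eqref{eq:charge} and \eqref{eq:Ep},
\[
 \E_\mu\widetilde B\le40L^4\,\E_\mu(\widetilde N+2\widetilde T)+4nd^{-2}+2d^2\delta .
\]
Together with \eqref{eq:approx}, and since $d$ is large, this yields
\[
 \E_\mu B/s\le\Lambda(\E_\mu T/t+\E_\mu N)+4nd^{-2}+d^4\delta .
\]
Finally, $d^4\delta_v\le d^{-2}+d^{10}\delta_v^2\le d^{-2}+d^{10}\epsilon_v$, and $5d^{-2}\le1/d$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:local}]
Put
\[
 u_0=L^{-50},\qquad u_{j+1}=u_j^{6/5},\qquad z=\frac{L}{100\,d\log L}.
\]
Start at depth $0$ with $\lambda=1/2$ and $s=t=u_0$, and occupy each vertex independently with
probability $z$. Stage $j$ starts at depth $j$ with $s=t=u_j$, and runs as follows.
\begin{enumerate}
\item Let $\eta=(u_j-d^{-2})d^{-14}$. Repeat $d^{14}$ times: replace $(\lambda,t,s)$ by
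\[
 (\lambda',t',s')=(\lambda e^{\Lambda\eta},\ t+\Lambda\eta,\ s-\eta),
\]
and perform one round with the new parameters. At the end $s=d^{-2}=\theta$.
\item Raise $t$ to $u_j^{9/10}$. If now $t\le1/d$, stop.
\item Otherwise append an independent uniform bit to each word, set $s=t=u_{j+1}$, and begin
stage $j+1$.
\end{enumerate}
The output $I$ is the set of occupied vertices that are not the tail of a tied or bad arc. Every
arc inside $I$ is forward, so $I$ is good.

\medskip\noindent\emph{The parameters.}
Step 2 does raise $t$, since $(1+\Lambda)u_j\le L^5u_j\le u_j^{9/10}$. If the procedure does not
stop in stage $j$, then $u_{j+1}=(u_j^{9/10})^{4/3}>d^{-2}$. We have $\sum_ju_j\le2u_0$, so
$\lambda\le\frac12e^{2\Lambda u_0}\le1$ throughout. Hence \eqref{eq:range} always holds.

The schedule of parameters depends only on $d$, and there are at most $L$ stages. In one round,
the new state of a vertex depends only on data within distance $4$. All random choices made at
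a vertex, including the resampling when it is a centre, can be read from its seed. This proves
(iii). Property (ii) holds because the law of each step is defined in terms of the typed graph
alone.

\medskip\noindent\emph{The size of $I$.}
We follow $F$, evaluated at the current distribution and the current parameters. Initially
\[
 F\ge nz\log\frac1{2z}-\frac{nd}{2}\,z^2\cdot50\log L
 =nz\Big(\log\frac1{2z}-\frac L4\Big)\ge0.7\,nzL .
\]
A change of parameters in step 1 changes $F$ by
\begin{align*}
 \Lambda\eta\,\E N+\log\frac{t'}{t}\,\E T-\log\frac{s}{s'}\,\E B
 &\ge\eta\Big(\Lambda\,\E N+\Lambda\frac{\E T}{t'}-\frac{\E B}{s'}\Big)\\
 &\ge-\frac{\eta n}{d}-\eta d^{10}\sum_v\epsilon_v .
\end{align*}
Here we applied Lemma \ref{lem:local} with the new parameters. Since $\eta\le d^{-14}$, Lemma
\ref{lem:round} shows that the following round recovers the last term. The total loss in step 1,
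over all stages, is therefore at most $(n/d)\sum_ju_j\le n/d$.

Step 2 does not decrease $F$, and step 3 leaves it unchanged. Indeed, in step 3 the entropy grows
by $\log2\cdot\E N$, which cancels the change in the factor $2^{-jN}$. Bad arcs become old and
keep the weight $d^{-2}$. Forward arcs stay forward. A tied arc had logarithmic weight
$\frac9{10}\log u_j$, and its expected logarithmic weight afterwards is
$\frac34\log u_{j+1}=\frac9{10}\log u_j$.

So at the end $F\ge0.7\,nzL-n/d$. On the other hand, \eqref{eq:gibbs} applied to the weight
$(2^{-j}/d)^N$ gives
\[
 \Ent(\mu)+\log(2^{-j})\,\E N\le L\,\E N+n\log(1+1/d).
\]
At the end $\lambda\le1$ and $t,s,\theta\le1/d$. Hence
\[
 F\le L\,\E(N-T-B-B_0)+n/d\le L\,\E|I|+n/d .
\]
It follows that $\E|I|\ge0.7\,nz-2n/(dL)\ge nz/2$, which is (i).
\end{proof}

\section{From the average to every vertex}\label{sec:fair}

Linear programming duality would now give a mixture of local procedures that serves every
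vertex. But the choice of a procedure from the mixture is global, and this destroys the bounded
range of dependence. We use a fixed point instead.

\begin{proposition}\label{prop:fair}
There is an absolute constant $c>0$ such that the following holds for all large integers $d$. Let
$D$ be a typed oriented graph with maximum degree at most $d$ and at most $\log^2d$ types. Then
there are independent random variables $(\zeta_v)_{v\in V(D)}$ and a random good set $I$ such
that, for every $v$,
\[
 \PP(v\in I)\ge\frac{c\log d}{d\log\log d},
\]
and the event $\{v\in I\}$ is determined by the $\zeta_u$ with $u$ within distance $d^{16}$ of $v$.
\end{proposition}

\begin{proof}
Write $V=V(D)$. For $h:V\to\mathbb Z_{\ge0}$, form $D_h$ as in Section \ref{sec:frac}, and give
each copy of $v$ the type of $v$. Delete the vertices whose degree in $D_h$ exceeds $4d$. By (R1),
at least half of the vertices remain. Run the procedure of Proposition \ref{prop:local}, with
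parameter $4d$, on what remains. This gives a good set $I_h$ of $D_h$ with
\[
 \E|I_h|\ge8\gamma\sum_v2^{h(v)},\qquad\text{where}\qquad
 8\gamma=\frac{\log(4d)}{1600\,d\log\log(4d)} .
\]
Let $I(h)=\{v:(v,0^{h(v)})\in I_h\}$. By (R2), this is a good set of $D$. By (R3) and Proposition
\ref{prop:local}(ii), all copies of $v$ are equally likely to lie in $I_h$. Hence
\begin{equation}\label{eq:walras0}
 \sum_v2^{h(v)}\,\PP(v\in I(h))\ge8\gamma\sum_v2^{h(v)} .
\end{equation}

Choose an integer $M$ with $\gamma2^M>|V|$. For $y\in[0,M]^V$, choose the values
$h(v)\in\{\lfloor y_v\rfloor,\lceil y_v\rceil\}$ independently, with $\E h(v)=y_v$. Let $P_v(y)$ be
the probability that $v\in I(h)$, taken over both $h$ and the procedure. The function $P_v$ is
continuous. Since $2^{y_v-1}\le2^{h(v)}\le2^{y_v+1}$, averaging \eqref{eq:walras0} gives
\begin{equation}\label{eq:walras}
 \sum_v2^{y_v}\big(P_v(y)-2\gamma\big)\ge0\qquad\text{for every }y\in[0,M]^V .
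\end{equation}
By Brouwer's theorem, the map of $[0,M]^V$ to itself given by
\[
 y_v\longmapsto\min\big\{M,\ \max\{0,\ y_v+\gamma-P_v(y)\}\big\}
\]
has a fixed point $y$. At this point, $P_v(y)\le\gamma$ if $y_v>0$, and $P_v(y)\ge\gamma$ if
$y_v<M$.

In \eqref{eq:walras}, a vertex with $y_v=0$ contributes at most $1$, and any other vertex
contributes at most $-\gamma2^{y_v}$. If some $y_v$ were equal to $M$, the sum would be at most
$|V|-\gamma2^M<0$. So $y_v<M$, and therefore $P_v(y)\ge\gamma$, for every $v$.

Fix this $y$ and put $I=I(h)$. Let $\zeta_v$ consist of $h(v)$ together with independent seeds for
all possible copies $(v,\sigma)$, $|\sigma|\le M$. These variables are independent. The projection
from $D_h$ to $D$ sends arcs to arcs. So by Proposition \ref{prop:local}(iii), the event
$\{v\in I\}$ is determined by the $\zeta_u$ within distance $(4d)^{15}+1\le d^{16}$ of $v$. The
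extra $1$ accounts for the deletion of vertices of large degree.
\end{proof}

\section{Colouring}\label{sec:col}

\begin{proposition}\label{prop:typed}
Let $\Delta$ be large. Every typed oriented graph with maximum degree at most $\Delta$ and at most
$2\log\Delta$ types can be covered by $O(\Delta\log\log\Delta/\log\Delta)$ good sets.
\end{proposition}

\begin{proof}
Let $d=\lceil\Delta^{1/20}\rceil$, so that $2\log\Delta\le\log^2d$. Let
$\gamma=c\log d/(d\log\log d)$ be the bound in Proposition \ref{prop:fair}. We prove the following.

\medskip\noindent\emph{Claim.} Let $\Delta/\log\Delta\le\Delta'\le\Delta$, and let $H$ be an induced
subgraph of maximum degree at most $\Delta'$. Then one can delete at most $9\Delta'/(d\gamma)$ good
sets from $H$ so that the rest has maximum degree at most $\Delta'/2$.

\medskip
Put $m=\lceil2\Delta'/d\rceil\le3\Delta'/d$. First partition $V(H)$ into sets $V_1,\dots,V_m$ so that
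every vertex of $H$ has at most $d$ neighbours in each set. To see that this is possible, assign the
vertices independently and uniformly. By Chernoff's bound, the condition fails at a given vertex
with probability at most $me^{-d/6}$. Each such event is independent of all but at most $\Delta^2$
of the others, so the local lemma applies. Fix such a partition.

In each $H[V_i]$ take $r=\lceil2/\gamma\rceil$ samples of the random good set from Proposition
\ref{prop:fair}, with all $mr\le9\Delta'/(d\gamma)$ samples independent. A given vertex is left
uncovered with probability at most $(1-\gamma)^r\le e^{-2}<1/6$.

The number $X_v$ of uncovered neighbours of $v$ is a sum of $m$ independent variables with values in
$[0,d]$, one for each $V_i$. Its mean is at most $\Delta'/6$. By Hoeffding's inequality,
\begin{equation}\label{eq:hoeff}
 \PP(X_v>\Delta'/2)\le\exp\Big(-\frac{2(\Delta'/3)^2}{md^2}\Big)
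 \le\exp\Big(-\frac{\Delta'}{14d}\Big).
\end{equation}
This event is determined by independent variables attached to vertices within distance $d^{16}+1$ of
$v$. It is therefore mutually independent of all but at most $\Delta^{2d^{16}+3}$ of the other such
events. For large $\Delta$ this number is at most $\exp(\Delta^{0.85})$, while the bound in
\eqref{eq:hoeff} is at most $\exp(-\Delta^{0.9})$. The local lemma proves the claim.

Apply the claim with $\Delta'=\Delta,\Delta/2,\Delta/4,\dots$ until the maximum degree is below
$\Delta/\log\Delta$. Then colour the rest greedily with independent sets. The number of good sets
used is at most
\begin{equation}\label{eq:total}
 \frac{18\Delta}{d\gamma}+\frac{\Delta}{\log\Delta}+1,
\end{equation}
which is $O(\Delta\log\log\Delta/\log\Delta)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:frac}(b)]
We may assume that $\Delta$ is large in terms of $\varepsilon$. Repeat the preceding proof with a
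single type and $d=\lceil\Delta^{\varepsilon/2}\rceil$. In each $H[V_i]$ use the random acyclic set
from Theorem \ref{thm:frac}(a), so that now $\gamma=\log d/(Cd)$. The bound \eqref{eq:hoeff} still
holds, since it uses only the independence of different samples. Moreover,
\[
 \frac{\Delta'}{14d}\ge\frac{\Delta^{1-\varepsilon/2}}{28\log\Delta}>\Delta^{1-\varepsilon}\ge\log n .
\]
So a union bound replaces the second use of the local lemma. The total \eqref{eq:total} is now
$O(\Delta/(\varepsilon\log\Delta))$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:col}]
Greedy colouring gives $\dic(D)\le k+1$, so we may assume that $k$ is large. Colour the vertices of
out-degree at most $k$ and the remaining vertices with separate palettes. Reversing all arcs does not
change $\dic$. So, at the cost of a factor $2$, we may assume that every out-degree is at most $k$.

Let $w_i(v)$ be the number of directed walks of length $i$ ending at $v$. Then
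$w_i(v)\le|V(D)|k^i$, so the series $y_v=\sum_{i\ge0}(2k)^{-i}w_i(v)$ converges. It satisfies
\begin{equation}\label{eq:y}
 y_v=1+\frac1{2k}\sum_{u\to v}y_u .
\end{equation}
Define the \emph{level} of $v$ to be $\ell(v)=\lfloor\log_2y_v\rfloor$. Obtain $D'$ from $D$ by
deleting every arc $u\to v$ with $\ell(u)<\ell(v)$.

If $u\to v$ is an arc of $D'$, then $y_u>y_v/2$. By \eqref{eq:y}, every in-degree in $D'$ is less
than $4k$, so $D'$ has maximum degree at most $5k$. Equation \eqref{eq:y} also gives $y_u<2ky_v$.
Thus every arc $u\to v$ of $D'$ satisfies
\[
 0\le\ell(u)-\ell(v)<\log_2(4k).
\]
Let the type of $v$ be $\ell(v)$ modulo $\lceil\log_2(4k)\rceil$. There are at most $2\log(5k)$ types,
and the ends of an arc of $D'$ have the same type only if they have the same level.

By Proposition \ref{prop:typed}, $D'$ can be covered by $O(k\log\log k/\log k)$ good sets. Let $I$ be
one of them. No arc of $D[I]$ decreases the level, since such an arc would lie in $D'$ and join
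different types. A directed cycle of $D[I]$ would therefore stay within one level, and so would be a
directed cycle of $D'[I]$. There is no such cycle. Hence every set in the cover is acyclic in $D$.
\end{proof}

\end{document}
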